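\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathrm i}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\rr}{\mathsf r}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf The Semiclassical Einstein--Klein--Gordon System:\\ Nonlinear Instability of Minkowski Spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Minkowski vacuum is a nonlinearly unstable solution of the semiclassical Einstein--Klein--Gordon system with positive mass. Unless the coupling is conformal, this holds for all values of the fourth-order renormalisation constants. For conformal coupling it holds outside an explicit region of these constants, and inside that region the linearised system has no exponential growth. The proof constructs an infinite-dimensional family of exact solutions with Hadamard states. No symmetry is imposed, the metric perturbations lie in every Sobolev space, and the solutions converge exponentially to the vacuum in the infinite past. The main tool is a sharp estimate, to all orders in the metric, for the renormalised stress-energy tensor.
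\end{abstract}

\tableofcontents

\section{Introduction}

In semiclassical gravity, a classical metric is driven by the expected stress-energy tensor of a quantum field. The simplest solution is Minkowski spacetime with the Poincar\'e vacuum. Growing solutions of the equations linearised about it have been known since the work of Horowitz \cite{Ho}. Recently Galanda, Meda, Murro, Pinamonti and Schmid \cite{GMMPS} gave a mathematical treatment of the linearised problem for a massive scalar field, and left the nonlinear problem for future work.

The passage to the full equations is not routine. No local existence theory is available for general metrics, the nonlinear terms are nonlocal and of the same order as the linear ones, and the state must satisfy the Hadamard condition. In this paper we overcome these difficulties for solutions that emerge from the vacuum in the infinite past. We show that exponential instability of the linearised system always implies nonlinear instability, and we determine exactly when it occurs.

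\subsection{The semiclassical Einstein--Klein--Gordon system}

Let $\phi$ be a real quantum field obeying $(\square_g-m^2-\xi R)\phi=0$, with $m>0$ and $\xi\in\R$, on a four-dimensional globally hyperbolic spacetime. Let $\omega$ be a {\bf Hadamard state} with two-point function $\omega_2$, and let
\[
\mathcal H=\mathsf u/\sigma+\mathsf v\log(\mu_0^2\sigma)
\]
be the Hadamard parametrix, where $\sigma$ is Synge's function. We truncate the series $\mathsf v=\sum\mathsf v_n\sigma^n$ at a high order, so that $\mathsf w=\omega_2-\mathcal H$ has as many continuous derivatives as needed. Square brackets denote coinciding point limits. With $\Phi=[\mathsf w]$ and $\Phi_{ab}=[\nabla_{(a}\nabla'_{b)}\mathsf w]$, the renormalised stress-energy tensor is \cite{Mo,HW}
\begin{equation}\label{eq:T}
\begin{aligned}
\jp{T_{ab}}_\omega={}&\Phi_{ab}-\tfrac12g_{ab}(g^{cd}\Phi_{cd}+m^2\Phi)+\xi(G_{ab}-\nabla_a\nabla_b+g_{ab}\square_g)\Phi\\
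&+\mathcal A g_{ab}+\alpha_1m^4g_{ab}+\alpha_2m^2G_{ab}+\alpha_3J_{ab}+\alpha_4I_{ab}.
\end{aligned}
\end{equation}
Here $J_{ab}$ and $I_{ab}$ are the variations of the integrals of $R^2$ and of the squared Weyl tensor. The scalar $\mathcal A$ is the multiple of $[\mathsf v_1]$ that makes \eqref{eq:T} conserved. The trace is
\begin{equation}\label{eq:trace}
g^{ab}\jp{T_{ab}}_\omega=\big(3(\xi-\tfrac16)\square_g-m^2\big)\Phi+\mathcal A',
\end{equation}
where $\mathcal A'$, like $\mathcal A$, is a linear combination of $m^4$, $m^2R$, $\square_gR$ and quadratic curvature invariants. The {\bf semiclassical Einstein equations} are
\begin{equation}\label{eq:SEE}
\E_{ab}:=\kappa_0^{-1}G_{ab}-\jp{T_{ab}}_\omega=0 .
\end{equation}
As in \cite{GMMPS}, we fix $\alpha_1$ so that the Minkowski metric $\eta$ and the vacuum $\omega_0$ solve \eqref{eq:SEE}.

\subsection{Summary of the main results and structure of the paper}

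The linearised equations involve the functions
\begin{equation}\label{eq:F}
\begin{aligned}
F_2(z)&=\frac z\kappa+c_2z^2+z^3\int_{4m^2}^\infty\frac{\mathcal S_2(M)\varrho(M)}{M^3(M-z)}\,dM,
&\mathcal S_2(M)&=\tfrac1{60}(M-4m^2)^2,\\
F_0(z)&=-\frac{2z}\kappa+c_0z^2+z^3\int_{4m^2}^\infty\frac{\mathcal S_0(M)\varrho(M)}{M^3(M-z)}\,dM,
&\mathcal S_0(M)&=\tfrac23\big(m^2+\tfrac12(1-6\xi)M\big)^2,
\end{aligned}
\end{equation}
where $\varrho(M)=(16\pi^2)^{-1}\sqrt{1-4m^2/M}$. The constant $\kappa$ is the renormalised gravitational coupling, which absorbs $\alpha_2$. We assume $\kappa>0$ throughout. The pair $(c_0,c_2)$ is an invertible affine function of $(\alpha_3,\alpha_4)$ and is arbitrary. We define the {\bf growth rate}
\[
\lambda:=\max\big\{\Re\sqrt{-z}\ :\ z\in\C\setminus[0,\infty),\ F_0(z)F_2(z)=0\big\},
\]
with $\lambda=0$ if there is no such $z$. We also set
\[
c_0^*:=\frac1{1440\pi^2},\qquad
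c_2^*:=-\min_{0<x\le4m^2}\Big(\frac1{\kappa x}+x\int_{4m^2}^\infty\frac{\mathcal S_2(M)\varrho(M)}{M^3(M-x)}\,dM\Big).
\]
Our first result settles the linear problem for all these parameters.

\begin{theorem}\label{thm:lin}
\begin{enumerate}
\item[(i)] For every smooth, past-compact, conserved source $S_{ab}$, the linearised equations $\E^{(1)}_{ab}[h]=S_{ab}$ have a smooth past-compact solution, unique up to gauge. If $S_{ab}$ has compact support, then in a suitable gauge $\|h(t)\|_{H^r}=O(e^{(\lambda+\delta)t})$ as $t\to+\infty$, for all $r$ and all $\delta>0$.
\item[(ii)] We have $\lambda=0$ if and only if $\xi=\frac16$, $c_0\ge c_0^*$ and $c_2\le c_2^*$.
\end{enumerate}
\end{theorem}

For a metric $g=-dt^2+\gamma_{ij}dx^idx^j$ and a state $\omega$, let $\mathsf c(t)$ be the $2\times2$ matrix of equal-time two-point functions of $(\psi,\partial_t\psi)$, where $\psi=(\det\gamma)^{1/4}\phi$. Let $\mathsf c_0$ be its vacuum value. Put $\Omega=(m^2-\Delta)^{1/2}$ and $D=\operatorname{diag}(\Omega^{1/2},\Omega^{-1/2})$, so that $D\mathsf c_0D$ is a constant matrix. Our main result is the following.

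\begin{theorem}\label{thm:main}
Suppose that $\lambda>0$, which is always the case if $\xi\ne\frac16$. Fix $\nu\in(\lambda/2,\lambda)$. There is a family of pairs $(g,\omega)$ on $\mathcal M=(-\infty,0)\times\R^3$, injectively parametrised by the elements $\varphi$ of a ball about the origin in an infinite-dimensional Hilbert space, with the following properties.
\begin{enumerate}
\item[(i)] The metric $g=-dt^2+(\delta_{ij}+h_{ij})dx^idx^j$ is smooth and globally hyperbolic, $\omega$ is a quasifree Hadamard state, and $(g,\omega)$ solves the nonlinear equations \eqref{eq:SEE} exactly.
\item[(ii)] For all $r,n\in\mathbb N$ and $t\le-1$,
\[
\|\partial_t^nh(t)\|_{H^r}+\|D(\mathsf c(t)-\mathsf c_0)D\|_{H^r\to H^r}\le C_{r,n}\|\varphi\|e^{\nu t}.
\]
\item[(iii)] For $t\le-1$, the Riemann tensor obeys $\sum_{i,j}\|R_{0i0j}(t)\|_{L^2}\ge c\|\varphi\|e^{\lambda t}$, with $c>0$.
\end{enumerate}
\end{theorem}

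Translating one nontrivial solution in time gives instability in the sense of Lyapunov.

\begin{corollary}
Let $\lambda>0$ and $\nu\in(\lambda/2,\lambda)$. There is $\delta_0>0$ such that, for all $r,n$ and all small $\epsilon>0$, the system \eqref{eq:SEE} has a smooth solution with Hadamard state for which
\begin{itemize}
\item at $t=0$, the metric, its first $n$ time derivatives and the state are $\epsilon$-close to the vacuum in the norms of Theorem \ref{thm:main}(ii);
\item at a time $T\le\nu^{-1}\log(1/\epsilon)+C_{r,n}$, the curvature has $L^2$-norm at least $\delta_0$.
\end{itemize}
\end{corollary}

Since $\nu$ may be taken arbitrarily close to $\lambda$, the exponent in Theorem \ref{thm:lin}(i) is also the rate of the nonlinear instability. The main theorem of \cite{GMMPS} concerns only the linearised system, and its proof requires $\xi\notin[\frac16,\frac14]$. Our linearised operator also differs from the one used there, as explained in Remark \ref{rem:compare}. No result of \cite{GMMPS} is used below.

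In Section \ref{sec:alg} we introduce algebras of perturbations whose frequencies lie in a cone. On this cone, the Riccati equation for the incoming vacuum behaves like an elliptic equation. Section \ref{sec:state} exploits this to show that $\jp{T_{ab}}_\omega$ is an analytic function of the metric, with a loss of four derivatives and one logarithm. Section \ref{sec:lin} shows that the inverse of the linearised operator regains this loss, apart from the trace at conformal coupling, which is treated separately. The fixed-point argument is given in Section \ref{sec:nonlin}.

\subsection{Future outlook}

We follow the solutions until the perturbation reaches a fixed small size, and we make no claim about their later fate. We do not solve the Cauchy problem for general data, nor do we prove nonlinear stability when $\lambda=0$. Our statements concern the equations \eqref{eq:SEE} as they stand. Whether their rapidly growing solutions should be discarded on physical grounds, as advocated in \cite{AMM}, is a separate question.

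\subsection{Historical survey}

Growing linear modes about flat space were studied in \cite{Ho,HH,Jo,Su,MV,AMM}, and for holographic matter in \cite{GKNN}. A complex pair of poles in the tensor sector already appears in \cite{To}. The spectral densities in \eqref{eq:F} and the splitting into two sectors are known \cite{AMM,GMMPS}. Meda and Pinamonti \cite{MP} showed in a toy model that a mass can restore linear stability.

For the nonlinear equations, existence theorems are available for cosmological spacetimes \cite{PS,GS,MPS}. The inversion of a logarithmic operator to avoid a loss of derivatives is due, in that setting, to Meda, Pinamonti and Siemssen \cite{MPS}. The other existence results reviewed in \cite{JA} assume maximal symmetry, a static or conformally static metric, or a stress-energy tensor proportional to the metric. We know of no earlier proof of nonlinear instability of the Minkowski vacuum for this system.

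Three of our tools are borrowed. The description of Hadamard states by a Riccati equation is due to Junker \cite{Ju} and to G\'erard and Wrochna \cite{GW1}, and the latter proved that incoming vacua are Hadamard \cite{GW2}. Finite parts of integrals of symbols are classical \cite{KV}. Building unstable solutions from sums of growing exponentials goes back to Lyapunov; see \cite{Gr} for partial differential equations.

\paragraph{General notation and conventions.}
The signature is $(-,+,+,+)$. Indices $a,b$ refer to spacetime and $i,j$ to space. Square roots and logarithms are principal. From now on we use units in which $m=1$. For $k=(s,p)\in\C\times\R^3$ we write
\[
e^{k\cdot x}=e^{st+\I p\cdot\mathbf x},\qquad k_a=(s,\I p),\qquad z=k^ak_a=-s^2-|p|^2 .
\]
Thus $z$ is the symbol of $\square$. If $\Re s>0$, then
\begin{equation}\label{eq:sqrt}
z\notin[0,\infty),\qquad \Re\sqrt{-z}\ge\Re s,\qquad |z|\ge(\Re s)^2 .
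\end{equation}
Indeed, $2(\Re\sqrt w)^2=|w|+\Re w$ does not decrease when a positive number is added to $w$.

\section{Exponentially decaying metric perturbations}\label{sec:alg}

In this section we set up the function spaces. Fix $\nu>0$ and $\Theta>0$, and let
\[
\Gamma=\{(s,p):\ \Re s\ge\nu,\ |\Im s|+|p|\le\Theta\Re s\},\qquad \Gamma_2=\Gamma\cap\{\Re s\ge2\nu\}.
\]
Then $\Gamma+\Gamma\subset\Gamma_2$. On $\Gamma$, the quantity $\jp k:=3+|s|+|p|$ is comparable to $\Re s$. Constants may depend on $\nu$ and $\Theta$.

Given a weight $w\ge1$, consider the complex measures $\mu$ on $\Gamma$ such that the image of $w|\mu|$ under $(s,p)\mapsto p$ has a density in $L^1\cap L^2(\R^3)$. Let $\|\mu\|_w$ be the sum of the two norms of this density. We obtain Banach spaces $\B^r$ for $w=\jp k^r$, and $\B^{r+}$ for $w=\jp k^r\log\jp k$, where $r\ge0$. A measure {\bf represents} the function
\[
f(x)=\int_\Gamma e^{k\cdot x}\,d\mu(k),\qquad x\in\mathcal M,
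\]
and we denote both by the same letter. Since $\jp k\le C\Re s$, the function is smooth, and
\begin{equation}\label{eq:decay}
\|\partial^\beta f(t)\|_{L^2\cap L^\infty}\le C_\beta e^{\nu t}\|f\|_{\B^0},\qquad t\le-1 .
\end{equation}
If $\mu$ is carried by $\Gamma_2$, then $\nu$ may be replaced by $2\nu$.

A Borel function $b(k_1,\dots,k_N)$ defines a multilinear map, which sends $(\mu_1,\dots,\mu_N)$ to the image of $b\,\mu_1\otimes\dots\otimes\mu_N$ under addition. By Young's inequality,
\begin{equation}\label{eq:multi}
w(k_1+\dots+k_N)|b|\le C\prod_nw_n(k_n)\quad\Longrightarrow\quad\|b(\mu_1,\dots,\mu_N)\|_w\le C\prod_n\|\mu_n\|_{w_n}.
\end{equation}
In particular, our spaces are algebras, and each derivative lowers $r$ by one.

We call a map {\bf analytic} if, near the origin, it is a constant plus a normally convergent series of such multilinear maps. Its terms of degree at least two take values in measures carried by $\Gamma_2$. The following is an immediate consequence of \eqref{eq:multi}.

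\begin{lemma}\label{lem:local}
Let $\gamma=\delta+h$, let $Q$ be analytic near $\delta$, and let $\sum|\beta_n|\le d\le4$. Then $h\mapsto Q(\gamma)\prod_n\partial^{\beta_n}\gamma$ is analytic from $\B^{4+}$ to $\C\oplus\B^{(4-d)+}$.
\end{lemma}

\begin{remark}
All maps are defined on measures, since different measures may represent the same function. This causes no ambiguity in their linear parts. These are continuous multipliers, and such a multiplier is determined by the functions it produces, as one sees by concentrating the measure near a point. We call a measure real if it is invariant under complex conjugation combined with $(s,p)\mapsto(\bar s,-p)$. Whenever a map represents a real quantity, we replace it by its real part in this sense.
\end{remark}

\section{The incoming vacuum and its stress-energy tensor}\label{sec:state}

Throughout this section, $g=-dt^2+\gamma_{ij}dx^idx^j$ with $\gamma=\delta+h$, where $h$ is real and small in $\B^{4+}$. As $\gamma$ is uniformly equivalent to $\delta$, the metric is globally hyperbolic. We first construct the state, and then estimate its stress-energy tensor.

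\subsection{The Riccati equation}

Put $\vartheta=(\det\gamma)^{1/4}$. The field $\psi=\vartheta\phi$ satisfies $\partial_t^2\psi+(\Omega^2+V)\psi=0$, where
\[
V=-\partial_i(\gamma^{ij}-\delta^{ij})\partial_j+U,\qquad U=\xi R+\vartheta^{-1}\partial_a(g^{ab}\partial_b\vartheta).
\]
We denote the ten coefficients of $V$ by $f_\alpha$, so that $f_{(i,i')}=\gamma^{ii'}-\delta^{ii'}$ and $f_\bullet=U$. By Lemma \ref{lem:local}, $f_{(i,i')}\in\B^{4+}$ and $f_\bullet\in\B^{2+}$ depend analytically on $h$. We look for solutions of
\begin{equation}\label{eq:ricc}
(Y^\pm)^2\pm\I\partial_tY^\pm=\Omega^2+V
\end{equation}
of the form $Y^\pm=\Omega^{1/2}(1+Z^\pm)\Omega^{1/2}$. This amounts to
\begin{equation}\label{eq:Z}
\pm\I\partial_tZ^\pm+\Omega Z^\pm+Z^\pm\Omega=\Omega^{-1/2}V\Omega^{-1/2}-Z^\pm\Omega Z^\pm .
\end{equation}

We expand in powers of $V$. A {\bf word} is a sequence of letters $(\alpha_1,k_1),\dots,(\alpha_N,k_N)$ with $k_n=(s_n,p_n)\in\Gamma$. Given a word and $q\in\R^3$, set
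\[
S_n=\sum_{l\le n}s_l,\qquad q_n=q+\sum_{l\le n}p_l,\qquad\Omega_n=\sqrt{1+|q_n|^2},\qquad K=\sum_{n=1}^N\jp{k_n}.
\]
Note that $cK\le\Re S_N\le|S_N|\le K$. Define
\[
v_n=\frac{(q_n)_i(q_{n-1})_{i'}}{\Omega_n\Omega_{n-1}}\ \text{ if }\alpha_n=(i,i'),\qquad v_n=\frac1{\Omega_n\Omega_{n-1}}\ \text{ if }\alpha_n=\bullet .
\]
An operator has {\bf amplitudes} $a(q)$, one for each word, if its left symbol is
\begin{equation}\label{eq:symbol}
\sum_N\sum_{\alpha_1,\dots,\alpha_N}\int e^{(k_1+\dots+k_N)\cdot x}\,a(q)\,df_{\alpha_1}(k_1)\cdots df_{\alpha_N}(k_N).
\end{equation}
The amplitude of a product is the $(N,0)$ entry of the product of the triangular matrices formed by the amplitudes of subwords. Hence \eqref{eq:Z} holds if $Z^\pm$ has the amplitudes $Z^\pm_{N0}$ defined, for $0\le l<n\le N$, by
\begin{equation}\label{eq:rec}
\big(\Omega_n+\Omega_l\pm\I(S_n-S_l)\big)Z^\pm_{nl}=\delta_{n,l+1}\sqrt{\Omega_n\Omega_l}\;v_n-\sum_{l<j<n}Z^\pm_{nj}\,\Omega_j\,Z^\pm_{jl}.
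\end{equation}

\begin{lemma}\label{lem:Z}
There are constants $C,R_0$, independent of the word, such that the following hold.
\begin{enumerate}
\item[(i)] For real $q$,
\[
|Z^\pm_{nl}|\le C^{n-l}\prod_{l<j\le n}\ell_j,\qquad \ell_j:=\frac{\sqrt{\Omega_j\Omega_{j-1}}\,|v_j|}{\Omega_j+\Omega_{j-1}+|s_j|}\le1 .
\]
\item[(ii)] Let $q=\rr\theta$ with $\theta\in S^2$. Then $\Omega_n/\rr$ and $Z^\pm_{nl}$ extend holomorphically to $|\rr|>R_0K$, including $\rr=\infty$. In this region $|\Omega_n/\rr-1|\le\frac14$ and $|Z^\pm_{nl}|\le C^{n-l}\prod_{l<j\le n}|v_j|$. Moreover $|v_j|\le C$, and $|v_j|\le CK^{-2}$ if $\alpha_j=\bullet$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solving \eqref{eq:rec} expresses $Z^\pm_{nl}$ as a sum over the binary trees with $n-l$ leaves, of which there are at most $4^{n-l}$. Each tree contributes the product of the leaves $Z^\pm_{j,j-1}$ and of $n-l-1$ factors of the form
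\begin{equation}\label{eq:node}
\frac{-\Omega_j}{\Omega_{n'}+\Omega_{l'}\pm\I S},\qquad S=S_{n'}-S_{l'},\quad l'<j<n'.
\end{equation}
Since $|\Im S|\le\Theta\Re S$, the denominator has modulus at least $c(\Omega_{n'}+\Omega_{l'}+|S|)$. The cone condition also gives $\Omega_j\le\Omega_{l'}+\Theta\Re S$. So \eqref{eq:node} is bounded, and each leaf is bounded by $C\ell_j$. This proves (i).

For (ii), observe that $\Omega_n^2/\rr^2=1+O(1/R_0)$ and $S/\rr=O(1/R_0)$. If $R_0$ is large, every denominator is $\rr$ times a holomorphic function close to $2$, and the same expansion applies.
\end{proof}

\subsection{The state}

By Lemma \ref{lem:Z}(i), the series for $Z^\pm(t)$ converges and has norm at most $\frac14$ on $L^2$. A word acts on $H^r$ with norm at most $C_rC^NK^{|r|}e^{t\Re S_N}$. Since $K\le C\Re S_N$, the operators $Z^\pm(t)$ are bounded on every $H^r$ and smooth in $t<0$, and
\begin{equation}\label{eq:Zdecay}
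\|Z^\pm(t)\|_{H^r\to H^r}\le C_re^{\nu t}\|h\|_{\B^{4+}},\qquad t\le-1 .
\end{equation}
The operator $\mathsf X:=(2+Z^++Z^-)^{-1}$ is also a series of words, and $\mathsf X-\frac12$ obeys the same estimates.

The left side of \eqref{eq:Z} is inverted, order by order, by
\[
W\longmapsto\mp\I\int_{-\infty}^te^{\pm\I\Omega(t-t')}W(t')e^{\pm\I\Omega(t-t')}\,dt'.
\]
As $V$ is real and symmetric, induction on $N$ gives $(Z^\pm)^T=Z^\pm$ and $(Z^+)^*=Z^-$. Thus $\mathsf C:=(Y^++Y^-)^{-1}=\Omega^{-1/2}\mathsf X\Omega^{-1/2}$ is real, symmetric and positive.

\begin{proposition}\label{prop:state}
There is a quasifree Hadamard state $\omega$ on $(\mathcal M,g)$ such that, for all $t<0$,
\[
\mathsf c(t)=\begin{pmatrix}\mathsf C&\I\mathsf CY^-\\-\I Y^+\mathsf C&Y^+\mathsf CY^-\end{pmatrix}.
\]
It satisfies $\|D(\mathsf c(t)-\mathsf c_0)D\|_{H^r\to H^r}\le C_re^{\nu t}\|h\|_{\B^{4+}}$ for $t\le-1$.
\end{proposition}

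\begin{proof}
We have $\mathsf c=e\,\mathsf Ce^*\ge0$, with $e=\binom1{-\I Y^+}$. From $\mathsf C(Y^++Y^-)=1$ we obtain $\mathsf c-\mathsf c^T=\left(\begin{smallmatrix}0&\I\\-\I&0\end{smallmatrix}\right)$, which are the commutation relations. Let $\mathsf L=\left(\begin{smallmatrix}0&1\\-\Omega^2-V&0\end{smallmatrix}\right)$. Equation \eqref{eq:ricc} gives
\[
\partial_te=\mathsf Le+\I eY^+,\qquad\partial_t\mathsf C=-\I Y^+\mathsf C+\I\mathsf CY^-,
\]
and hence
\begin{equation}\label{eq:cov}
\partial_t\mathsf c=\mathsf L\mathsf c+\mathsf c\mathsf L^T .
\end{equation}
So the matrices $\mathsf c(t)$ are the Cauchy data of a single positive bisolution, which defines a quasifree state. The estimate follows from \eqref{eq:Zdecay}.

To prove the Hadamard property, we first show that $Y^\pm$ is pseudodifferential. The amplitudes of $Y^\pm-\Omega$ are $\sqrt{\Omega_N\Omega_0}\,Z^\pm_{N0}$. The $q$-derivatives of order $|\beta|$ of each leaf, and of each factor \eqref{eq:node}, are bounded by $C_\beta(\min_n\Omega_n)^{-|\beta|}\le C_\beta(2K/\Omega_0)^{|\beta|}$. Powers of $N$ and $K$ are harmless in \eqref{eq:symbol} when $t<0$. Therefore $Y^\pm(t)$ is a smooth family with symbols in $S^1_{1,0}$. For small $h$, these symbols differ from $\Omega_0$ by at most $\Omega_0/2$.

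Let $\Upsilon(x)$ be the vector-valued distribution obtained by applying $\psi(x)$ to the GNS vector of $\omega$. By \cite[Sections 2 and 6]{SVW}, $\omega$ is Hadamard if $\mathrm{WF}(\Upsilon)$ lies in the same half of the null cone as it does for the vacuum. The field equation confines $\mathrm{WF}(\Upsilon)$ to null covectors $(\zeta,q)$, for which $q\ne0$. The form of $\mathsf c$ shows that $(-\I\partial_t-Y^-)\Upsilon=0$. Microlocally in $q\neq0$, this is a pseudodifferential equation on spacetime \cite[Theorem 18.1.35]{Hor}. It is elliptic for $\zeta<0$, where its symbol has modulus at least $|\zeta|+\Omega_0/2$. Hence $\zeta>0$ on $\mathrm{WF}(\Upsilon)$, as for $h=0$.
\end{proof}

\subsection{Renormalisation to all orders}

Let $\mathsf w^\psi(x,x')=\vartheta(x)\vartheta(x')\mathsf w(x,x')$. We need the quantities
\[
\Psi^{(2)}=[\mathsf w^\psi],\qquad\Psi^{(4)}_{ab}=[\partial_a\partial'_b\mathsf w^\psi],
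\]
labelled by their dimension $d\in\{2,4\}$. The corresponding unsubtracted equal-time kernels are those of
\begin{equation}\label{eq:ops}
\Omega^{-1/2}\mathsf X\Omega^{-1/2}\quad(d=2),\qquad\Omega^{1/2}\mathsf d^+_a\mathsf X\mathsf d^-_b\Omega^{1/2}\quad(d=4),
\end{equation}
where $\mathsf d_0^\pm=\mp\I(1+Z^\pm)$ and $\mathsf d_j^\pm=\pm\partial_j\Omega^{-1}$.

Fix a radial function $\chi\in C_c^\infty(\R^3\setminus\{0\})$ with integral one. In a word with $N\ge1$, let $n_*$ be the first position at which $\jp{k_n}$ is maximal, so that $K\le N\jp{k_{n_*}}$. Put $\iota=1$ if $\alpha_{n_*}=\bullet$, and $\iota=0$ otherwise. The next lemma is the central estimate.

\begin{lemma}\label{lem:FP}
Let $a(q)$ be an amplitude of one of the operators \eqref{eq:ops}, with $N\ge1$. As $\Lambda\to\infty$,
\[
\int a(q)\hat\chi(q/\Lambda)\,\frac{d^3q}{(2\pi)^3}=\sum_{j<d}\chi_j\bar a_j\Lambda^{d-j}+\bar a_d\log\Lambda+b+o(1).
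\]
The constants $\chi_j$ depend only on $\chi$ and $d$. The coefficients $\bar a_j$ with $j\le d$, and the remainder for $\Lambda\ge1$, are bounded by $C^NK^{d+1}$. Furthermore,
\begin{equation}\label{eq:key}
|\bar a_d|+|b+\bar a_d\log S_N|\le C^NK^{d-2\iota}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rr_0=2R_0K$. Expanding $\mathsf X$ in a geometric series writes $a$ as a sum of at most $C^N$ products of entries of $Z^\pm$, times the outer factors in \eqref{eq:ops}. Every letter occurs exactly once in each product.

For $|q|\le\rr_0$, all $\Omega_n$ are at most $CK$. Lemma \ref{lem:Z}(i) then gives
\[
|a(q)|\le C^NK^{d-2}(\Omega_0\Omega_N)^{-1/2}\ell_{n_*}.
\]
If $\iota=0$, we use $\ell_{n_*}\le1$. If $\iota=1$, we use $|s_{n_*}|\ge cK/N$, which yields $\ell_{n_*}\le CNK^{-1}(\Omega_{n_*}\Omega_{n_*-1})^{-1/2}$. Now $\int_{|q|\le\rr_0}\Omega_n^{-\beta}d^3q\le CK^{3-\beta}$ for $\beta=1,2$. H\"older's inequality gives, in both cases,
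\[
\int_{|q|\le\rr_0}|a(q)|\,d^3q\le C^NK^{d-2\iota}.
\]

For $|q|\ge\rr_0$, Lemma \ref{lem:Z}(ii) and Cauchy's estimates give the convergent expansion
\[
a(\rr\theta)=\sum_{j\ge0}a_j(\theta)\rr^{d-3-j},\qquad|a_j|\le C^NK^{-2\iota}(R_0K)^j .
\]
Set $\bar a_j=(2\pi)^{-3}\int_{S^2}a_j$. Since $\hat\chi$ is a radial Schwartz function with $\hat\chi(0)=1$, termwise integration gives the asserted expansion, with
\begin{equation}\label{eq:b}
b=\int_{|q|\le\rr_0}a(q)\frac{d^3q}{(2\pi)^3}+\sum_{j\ne d}\frac{\bar a_j\rr_0^{d-j}}{j-d}+\bar a_d(\chi_d-\log\rr_0).
\end{equation}
The same bounds control the remainder. Finally, $\log S_N-\log\rr_0$ is bounded, and \eqref{eq:key} follows.
\end{proof}

\begin{proposition}\label{prop:analytic}
The tensor $\E_{ab}$ of $(g,\omega)$ is represented by an analytic map from $\B^{4+}$ to $\B^0$ that vanishes at $h=0$. If $\xi=\frac16$, then $\Phi$ is represented by an analytic map from $\B^{4+}$ to $\C\oplus\B^{2+}$.
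\end{proposition}

\begin{proof}
Evaluate the kernel $\mathsf w^\psi$, or $\partial_a\partial_b'\mathsf w^\psi$, at the points $(t,\mathbf x)$ and $(t,\mathbf x-\mathbf y/\Lambda)$, and integrate against $\chi(\mathbf y)$. As $\Lambda\to\infty$, the result tends to $\Psi^{(d)}(t,\mathbf x)$. Only spacelike separated points occur, so the contributions of $\omega_2$ and $\mathcal H$ can be computed separately.

\smallskip\noindent\emph{The parametrix.}
The Taylor coefficients of $\sigma$, $\mathsf u$ and $\mathsf v_n$ at the diagonal are universal polynomials in $\gamma^{-1}$, the jets of $\gamma$ and $m^2$. They are homogeneous under scaling. At equal times, $\sigma=\frac12\Lambda^{-2}\gamma_{ij}y^iy^j+O(\Lambda^{-3})$. Hence the contribution of $\mathcal H$ has an expansion in powers of $\Lambda$ and $\log\Lambda$. Its constant term is a sum of jets with at most $d$ derivatives in total, with coefficients of the form
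\[
Q(\gamma)\int\chi(\mathbf y)\,y^\beta(\gamma_{ij}y^iy^j)^{-l}\big(\log\gamma_{ij}y^iy^j\big)^{l'}d^3y,\qquad l'\in\{0,1\}.
\]
Here $Q$ and the integral are analytic near $\gamma=\delta$. So Lemma \ref{lem:local} applies to this constant term.

\smallskip\noindent\emph{The state.}
The contribution of $\omega_2$ is the integral of the symbol \eqref{eq:symbol} against $(2\pi)^{-3}\hat\chi(q/\Lambda)$. We apply Lemma \ref{lem:FP} to each word; the empty word gives a constant finite part. The factor $|e^{S_Nt}|\le e^{-c|t|K}$ permits dominated convergence. The divergent terms must cancel those of $\mathcal H$, and we are left with
\begin{equation}\label{eq:Psi}
\Psi^{(d)}=\text{(local terms)}+\mathcal Q^{(d)}-\log(\partial_t)\,\mathcal R^{(d)} .
\end{equation}
Here $\mathcal Q^{(d)}$ and $\mathcal R^{(d)}$ are the series in $f_\alpha$ with multipliers $b+\bar a_d\log S_N$ and $\bar a_d$ respectively, and $\log(\partial_t)$ is multiplication by $\log s$.

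Let $w=\jp k^{4-d}\log\jp k$. By \eqref{eq:key} and $K\le N\jp{k_{n_*}}$, the product of $w(k_1+\dots+k_N)$ with either multiplier is at most
\[
C^N\jp{k_{n_*}}^{4-2\iota}\log\jp{k_{n_*}} .
\]
This is $C^N$ times the weight of the space containing $f_{\alpha_{n_*}}$. By \eqref{eq:multi}, both series are analytic with values in $\B^{(4-d)+}$. Therefore $\Psi^{(d)}$ is analytic with values in $\C\oplus\B^{4-d}$. With $\upsilon_a=\partial_a\log\vartheta$, we have
\[
\Phi=\vartheta^{-2}\Psi^{(2)},\qquad\Phi_{ab}=\vartheta^{-2}\big(\Psi^{(4)}_{(ab)}-\upsilon_{(a}\partial_{b)}\Psi^{(2)}+\upsilon_a\upsilon_b\Psi^{(2)}\big).
\]
The first claim now follows from \eqref{eq:T} and the choice of $\alpha_1$.

\smallskip\noindent\emph{Conformal coupling.}
Since $[\mathsf v_0]=(16\pi^2)^{-1}(1+(\xi-\frac16)R)$, the cancellation of the $\log\Lambda$ terms shows that, for $\xi=\frac16$,
\[
\mathcal R^{(2)}=-(8\pi^2)^{-1}(\vartheta^2-1)
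\]
as functions. The action of $\log(\partial_t)$ depends only on the represented function, because $\log s=\int_0^\infty(e^{-u}-e^{-su})\,du/u$. We may therefore use the right side, which lies in $\B^{4+}$, in \eqref{eq:Psi}. The last term of \eqref{eq:Psi} then lies in $\B^4\subset\B^{2+}$.
\end{proof}

\section{Linearised semiclassical Einstein equations}\label{sec:lin}

We now identify the linear part of $\E_{ab}$, locate the zeros of its symbol, and prove Theorem \ref{thm:lin}. With $\tau_{ab}=\eta_{ab}-k_ak_b/z$, the scalar and transverse-traceless projectors are
\[
(P_0h)_{ab}=\tfrac13\tau_{ab}\tau^{cd}h_{cd},\qquad(P_2h)_{ab}=\tau_a{}^c\tau_b{}^dh_{cd}-(P_0h)_{ab}.
\]
We shall use the function
\[
\mathcal J(z)=z\int_4^\infty\frac{\varrho(M)\,dM}{M(M-z)}=-\frac1{16\pi^2}\int_0^1\log\big(1-u(1-u)z\big)\,du .
\]
It extends continuously to both sides of the cut $[4,\infty)$, and equals $-(16\pi^2)^{-1}\log(-z)+O(1)$ uniformly as $|z|\to\infty$. Polynomial division shows that $F_j-\mathcal S_j\mathcal J$ is a polynomial of degree at most two.

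\subsection{The linear response}

\begin{proposition}\label{prop:lin}
On exponentials $h_{ab}=\varepsilon_{ab}e^{k\cdot x}$ with $\Re s>0$, the retarded linearisation of $\E_{ab}$ about $(\eta,\omega_0)$ is
\begin{equation}\label{eq:lin}
\E^{(1)}[h]=-\tfrac12\big(F_2(z)P_2+F_0(z)P_0\big)h,
\end{equation}
with $F_j$ as in \eqref{eq:F}. For $\varepsilon_{0a}=0$, this is the linear part of the map in Proposition \ref{prop:analytic}.
\end{proposition}

\begin{proof}
\emph{Step 1: covariance.}
Let $k$ range over the tube of complex covectors whose real part is timelike with positive time component. A dot denotes the first variation in the direction $h$. We work with $|\det g|^{1/4}\phi$, for which the Klein--Gordon operator $\mathcal P$ is symmetric. If $\mathsf G$ is the flat retarded operator and $\omega^0_2$ is the vacuum two-point function, the retarded response is
\[
\dot\omega_2=-(\mathsf G\dot{\mathcal P}\otimes1+1\otimes\mathsf G\dot{\mathcal P})\,\omega_2^0 .
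\]
Write $\omega^0_2$ as an integral of plane waves with momenta $\mathsf p$ on one mass shell. Then $\mathsf G$ acts by division by $z\pm2\I k\cdot\mathsf p$, whose modulus is bounded below locally uniformly in $k$. Thus
\[
\dot\omega_2=e^{k\cdot x}A(x-x')+e^{k\cdot x'}A'(x-x'),
\]
where $A$ and $A'$ are tempered and have spectrum on that shell.

Consequently $\dot\omega_2$, like $\dot{\mathcal H}$, has its wavefront set in a positive-frequency cone that is disjoint from its transpose. Applied to the commutator function, the formula for $\dot\omega_2$ gives the variation of that function. By the Hadamard expansion of the Green operators \cite[Chapter 2]{BGP}, $\dot\omega_2$ and $\dot{\mathcal H}$ therefore have the same antisymmetric part, up to a truncation error of high regularity. So $\dot{\mathsf w}=\dot\omega_2-\dot{\mathcal H}$ is symmetric up to such an error, and hence is itself of high regularity. These statements are locally uniform in $k$, so $\dot{\mathsf w}$ is holomorphic in $k$.

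Inserting $\dot{\mathsf w}$ in \eqref{eq:T} defines $\E^{(1)}$ as a holomorphic, Lorentz covariant multiplier. It is conserved, because conservation follows from the field equation and the Hadamard recursion, which hold to first order. It also annihilates $h=\mathcal L_X\eta$, for $X$ proportional to $e^{k\cdot x}$. Indeed, in that case $\dot{\mathcal P}=[\mathcal L_X,\mathcal P]$, so that $\dot\omega_2=\mathcal L_X\omega_2^0$ and $\E^{(1)}=\mathcal L_X\E[\eta,\omega_0]=0$.

For real $k$, the transverse symmetric tensors split under the stabiliser of $k$ into spin two and spin zero. Schur's lemma and analytic continuation give \eqref{eq:lin}, for some functions $F_0,F_2$ holomorphic on $\C\setminus[0,\infty)$.

\smallskip\noindent\emph{Step 2: comparison with Section \ref{sec:state}.}
Let $p$ be real and $\varepsilon_{0a}=0$. The Cauchy data of $\dot\omega_2$, and the part of $\mathsf c$ that is linear in $h$, both solve the linearisation of \eqref{eq:cov}. Both are $e^{k\cdot x}$ times a Fourier multiplier. They coincide, because the homogeneous equation has only the imaginary exponents $\pm\I\Omega_1\pm\I\Omega_0$. The finite parts in Proposition \ref{prop:analytic} are linear in the kernel, so the linear part of \eqref{eq:Psi} is the coinciding point limit computed from $\dot{\mathsf w}$.

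\smallskip\noindent\emph{Step 3: the nonlocal terms.}
Take $p=0$ and put $M=4\Omega_0^2$. We suppress the factor $e^{st}$. By \eqref{eq:rec},
\[
\dot{\mathsf C}=-\frac{\dot V}{\Omega_0(M-z)},\qquad\text{while}\qquad\frac{d^3q}{(2\pi)^3\Omega_0}=\varrho(M)\,dM\quad\text{on radial functions}.
\]
For a polynomial $Q(M,z)$, the finite part of $\int Q\varrho\,(M-z)^{-1}dM$ is $Q(z,z)\mathcal J(z)$ plus a polynomial of degree at most $\deg Q$. Below, $\equiv$ denotes equality up to polynomials in $s$ of degree at most four, or at most two in the case of $\dot\Phi$.

If $h_{ij}$ is traceless, then $\dot V=-h_{ij}q_iq_j$. The angular average of $q_iq_j\,q_{i'}q_{j'}h_{i'j'}$ is $\frac2{15}|q|^4h_{ij}$, and $|q|^2=(M-4)/4$. Hence $\dot T_{ij}\equiv\frac12\mathcal S_2(z)\mathcal J(z)h_{ij}$.

If $h_{ij}=2\delta_{ij}$, then $\dot V=-2|q|^2+(6\xi-\frac32)s^2$, which equals $2+(1-6\xi)z$ at $M=z$. Hence $\dot\Phi\equiv-(2+(1-6\xi)z)\mathcal J$, and by \eqref{eq:trace} the trace of $\dot T$ is $\equiv3\mathcal S_0\mathcal J$.

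In both sectors we conclude that $F_j\equiv\mathcal S_j\mathcal J$.

\smallskip\noindent\emph{Step 4: the polynomial terms.}
For one-letter words, the denominators $\Omega_1+\Omega_0\pm\I s$ stay away from zero when $(s,p)$ is small and complex. Formula \eqref{eq:b}, with $\rr_0$ fixed, shows that the spatial components of the multiplier \eqref{eq:lin} extend holomorphically to $(s,p)=0$. For $p=(0,0,p_3)$, the components $(12,12)$, $(11,22)$, $(13,13)$ and $(33,33)$ are constant multiples of
\[
F_2,\qquad F_0-F_2,\qquad F_2\,\frac{s^2}z,\qquad(F_0+2F_2)\frac{s^4}{z^2}.
\]
The first two exclude odd powers of $\sqrt{-z}$ from $F_2$ and $F_0$. The third gives $F_2(0)=0$, and the fourth gives $F_0+2F_2=O(z^2)$. This is \eqref{eq:F}, with $\kappa^{-1}:=F_2'(0)$. Finally, $G^{(1)}=-\frac z2(P_2-2P_0)h$, while $J^{(1)}$ and $I^{(1)}$ are nonzero multiples of $z^2P_0h$ and $z^2P_2h$. This gives the stated dependence on the renormalisation constants.
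\end{proof}

\begin{remark}\label{rem:compare}
The scalar equation of \cite{GMMPS} contains a term $\tilde\alpha_1^{\rm S}m^4\bar h^{\rm S}$ with $\tilde\alpha^{\rm S}_1=1/(64\pi^2)$, from which a small universal growth rate is derived. Step 4 shows that $F_0(0)=0$, so this term is absent from the linearisation of \eqref{eq:SEE}. The value in \cite{GMMPS} is obtained by treating a constant rescaling of $\eta$ as a change of $m$ at fixed $\mu_0$. However, such a rescaling also rescales $\sigma$ in the parametrix. The new spacetime is isometric to Minkowski spacetime, and its vacuum stress-energy tensor vanishes. In addition, with the retarded operator normalised as in \cite[Section 4]{GMMPS}, the nonlocal terms there have the opposite sign to those found in Step 3.
\end{remark}

\subsection{The zeros of the symbol}

\begin{proposition}\label{prop:zeros}
In $\C\setminus[0,\infty)$, counting multiplicity:
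\begin{enumerate}
\item[(i)] $F_0$ has no zero if $\xi=\frac16$ and $c_0\ge c_0^*$, and otherwise has exactly one zero, which is negative;
\item[(ii)] $F_2$ has no zero if $c_2\le c_2^*$, and otherwise has exactly two.
\end{enumerate}
Moreover, for every $\delta>0$ there is $c>0$ such that, whenever $\Re\sqrt{-z}\ge\lambda+\delta$,
\begin{equation}\label{eq:lower}
|F_2|\ge c|z|^2\log(2+|z|),\qquad
|F_0|\ge c\begin{cases}|z|^2\log(2+|z|),&\xi\ne\frac16,\\|z|^2,&\xi=\frac16,\ c_0\ne c_0^*,\\|z|,&\xi=\frac16,\ c_0=c_0^*.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
(i) The function
\[
\frac{F_0(z)}{z^2}=-\frac2{\kappa z}+c_0+\int_4^\infty\frac{\mathcal S_0\varrho}{M^3}\,\frac z{M-z}\,dM
\]
has positive imaginary part in the upper half-plane, so it has no nonreal zeros. On $(-\infty,0)$ it has positive derivative, and it increases from $c_0-\int\mathcal S_0\varrho M^{-3}dM$ to $+\infty$. The last integral is infinite if $\xi\ne\frac16$. If $\xi=\frac16$, it equals $\frac23\cdot\frac1{16\pi^2}\cdot\frac1{60}=c_0^*$.

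(ii) If $c_2\le c_2^*$, then $F_2(x_0)=0$ for some $x_0\in(0,4]$. Subtracting the value at $x_0$ gives
\[
\frac{F_2(z)}{z^2}=(z-x_0)\Big(-\frac1{\kappa x_0z}+\int_4^\infty\frac{\mathcal S_2\varrho\;dM}{M^2(M-x_0)(M-z)}\Big).
\]
The bracket is positive for $z<0$ and nonreal for nonreal $z$, so there is no zero.

If $c_2>c_2^*$, then $F_2(z)/z$ is positive on $[0,4]$. It has positive imaginary part on the upper side of $(4,\infty)$, and it is asymptotic to $-z\log(-z)/(960\pi^2)$. Traverse the boundary of a large disc slit along $[0,\infty)$. Up to errors that tend to zero, the argument increases by $\pi$ on each side of the slit and by $2\pi$ on the circle. Hence there are two zeros.

For large $|z|$, the bounds \eqref{eq:lower} follow from the asymptotics of $\mathcal J$ and, when $\xi=\frac16$, from the identity
\[
F_0(z)=(c_0-c_0^*)z^2-\Big(\frac2\kappa+\frac1{144\pi^2}\Big)z+\frac23\mathcal J(z).
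\]
The rest of the region is compact and free of zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Part (ii) is contained in Proposition \ref{prop:zeros}. For (i), consider the tube of Step 1, translated by $(\lambda+\delta,0)$. Applying \eqref{eq:sqrt} in the rest frame of $\Re k$ gives $\Re\sqrt{-z}\ge\lambda+\delta$ there. So $F_j^{\pm1}$ and $P_j$ are holomorphic and polynomially bounded on this tube. By the Paley--Wiener--Schwartz theorem, they are Laplace transforms of distributions supported in the future cone. They therefore act by convolution on smooth past-compact fields.

A conserved source satisfies $(P_0+P_2)S=S$, so $h=-2(F_2^{-1}P_2+F_0^{-1}P_0)S$ is a solution. If $\E^{(1)}[h]=0$, then $P_0h=P_2h=0$, which means that $h$ is pure gauge. If $S$ has compact support, Plancherel's theorem on $\Re s=\lambda+\delta$ shows that $e^{-(\lambda+\delta)t}h\in H^r(\R^4)$ for every $r$. This gives the bound.
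\end{proof}

\section{Nonlinear instability of the semiclassical Einstein equations}\label{sec:nonlin}

In this section we prove Theorem \ref{thm:main}. We solve six of the ten equations by a contraction argument, and recover the other four from the conservation law.

Let $z_*$ be a zero of $F_0$ or $F_2$ with $\Re\sqrt{-z_*}=\lambda$, and put $s(p)=\sqrt{-z_*-|p|^2}$. By continuity and \eqref{eq:sqrt}, there is $p_*>0$ such that $\nu\le\Re s(p)\le\lambda$ for $|p|\le p_*$. We choose $\Theta$ so large that $(s(p),p)\in\Gamma$ for these $p$.

\subsection{The reduced system}

Define
\[
\mathsf a_{ij}=\E_{ij}-\frac{\delta^{i'j'}\E_{i'j'}}{\delta^{i'j'}\gamma_{i'j'}}\,\gamma_{ij},\qquad\mathsf t=g^{ab}\E_{ab}.
\]
The tensor $\mathsf a$ is $\delta$-traceless. Let $\B^*$ denote $\B^0$, $\B^{0+}$ or $\B^{2+}$, according to the three cases in \eqref{eq:lower}.

\begin{proposition}\label{prop:reduced}
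The pair $(\mathsf a,\mathsf t)$ is represented by an analytic map $Lh+\mathcal N(h)$ from $\B^{4+}$ to $\B^0\oplus\B^*$, where $L$ is linear and $\mathcal N$ is at least quadratic. On measures carried by $\Gamma_2$, the multiplier $L$ has a bounded inverse.
\end{proposition}

\begin{proof}
For $\mathsf a$, and for $\mathsf t$ when $\xi\ne\frac16$, analyticity follows from Proposition \ref{prop:analytic}. If $\xi=\frac16$, then \eqref{eq:trace} shows that $\mathsf t-\Phi-c_\square\square_gR$, for a suitable constant $c_\square$, is a linear combination of $1$, $R$ and quadratic curvature invariants. All of these terms, and $\Phi$, lie in $\C\oplus\B^{2+}$, whereas $\square_gR\in\B^{0+}$. Comparing the coefficients of $z^2$ in the linear parts gives $c_\square=\frac12(c_0-c_0^*)$. So $\mathsf t\in\B^*$ in every case.

Now fix $k\in\Gamma_2$ and values $(\mathsf a,\mathsf t)$. We first look for a transverse symmetric tensor $E$ with trace $\mathsf t$ and with traceless spatial part $\mathsf a$. These conditions read
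\[
E_{ij}=\mathsf a_{ij}+\tfrac13(\mathsf t+E_{00})\delta_{ij},\qquad sE_{0j}=\I p_iE_{ij},\qquad\big(s^2+\tfrac13|p|^2\big)E_{00}=-p_i\mathsf a_{ij}p_j-\tfrac13|p|^2\mathsf t .
\]
By \eqref{eq:sqrt}, $|s^2+\frac13|p|^2|\ge c\jp k^2$. So $E$ exists, is unique, and obeys $|E|\le C(|\mathsf a|+|\mathsf t|)$.

Since $\Re\sqrt{-z}\ge2\nu>\lambda$, neither $F_0$ nor $F_2$ vanishes. The equation $\E^{(1)}[h]=E$ has the transverse solution
\[
\tilde h=-2\big(F_2^{-1}P_2E+\tfrac13F_0^{-1}\mathsf t\,\tau\big).
\]
The general solution is $h_{ab}=\tilde h_{ab}+k_aX_b+k_bX_a$. The conditions $h_{0a}=0$ determine
\[
X_0=-\frac{\tilde h_{00}}{2s},\qquad X_i=-\frac{\tilde h_{0i}+k_iX_0}s,
\]
and give $|h|\le C|\tilde h|$. Thus
\[
|h|\le C\,\frac{|\mathsf a|+|\mathsf t|}{|F_2(z)|}+C\,\frac{|\mathsf t|}{|F_0(z)|}.
\]
On $\Gamma$, $|z|$ is comparable to $\jp k^2$. The claim now follows from \eqref{eq:lower}.
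\end{proof}

\begin{lemma}\label{lem:constraints}
If $h$ is real and small in $\B^{4+}$, and $\mathsf a=0$ and $\mathsf t=0$, then $\E_{ab}=0$.
\end{lemma}

\begin{proof}
The hypotheses give $\E_{ij}=\frac13\E_{00}\gamma_{ij}$. Since $\omega$ is Hadamard, $\nabla^a\E_{ab}=0$. This reads
\[
\partial_t\E_{00}-\gamma^{ij}\partial_i\E_{0j}=O(|\partial\gamma||\E|),\qquad\partial_t\E_{0j}-\tfrac13\partial_j\E_{00}=O(|\partial\gamma||\E|).
\]
Let $\mathsf e(t)=\int(\E_{00}^2+3\gamma^{ij}\E_{0i}\E_{0j})\,d^3x$. Integration by parts and \eqref{eq:decay} give $\mathsf e'\le Ce^{\nu t}\mathsf e$ for $t\le-1$, and a similar bound on compact subsets of $(-1,0)$. By Proposition \ref{prop:analytic} and \eqref{eq:decay}, $\mathsf e(t)\to0$ as $t\to-\infty$. Gr\"onwall's lemma gives $\mathsf e=0$.
\end{proof}

\subsection{Construction of the unstable solutions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
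We first choose polarisations $\varepsilon(p)$, with $\varepsilon_{0a}=0$.
\begin{itemize}
\item If $F_0(z_*)=0$, take $\varepsilon_{ij}=\delta_{ij}+p_ip_j/s(p)^2$. This differs from $\eta_{ab}$ by a gauge term, so $P_2\varepsilon=0$.
\item Otherwise $F_2(z_*)=0$. Take a measurable family of real traceless matrices of norm one with $\varepsilon_{ij}p_j=0$. Then $P_0\varepsilon=0$.
\end{itemize}
In both cases $1\le|\varepsilon(p)|\le C$, and \eqref{eq:lin} annihilates $\varepsilon(p)$ at $k=(s(p),p)$.

Let $B=\{p:|p|\le p_*,\ p^1>0\}$, where $p^1$ is the first component of $p$. For $\varphi\in L^2(B)$, define
\[
h_\varphi(t,\mathbf x)=2\Re\int_Be^{s(p)t+\I p\cdot\mathbf x}\,\varepsilon(p)\varphi(p)\,d^3p .
\]
The corresponding measure is real, and satisfies $\|h_\varphi\|_{\B^{4+}}\le C\|\varphi\|$ and $Lh_\varphi=0$.

The values of $\mathcal N$ are carried by $\Gamma_2$, and near the origin
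\[
\|\mathcal N(h)-\mathcal N(h')\|\le C(\|h\|+\|h'\|)\|h-h'\|.
\]
By Proposition \ref{prop:reduced}, if $\varphi$ is small, then
\[
u\longmapsto-L^{-1}\mathcal N(h_\varphi+u)
\]
is a contraction on a ball of radius $C\|\varphi\|^2$ in the space of real elements of $\B^{4+}$ carried by $\Gamma_2$. Let $u$ be its fixed point, and put $h=h_\varphi+u$. Then $\mathsf a=0$ and $\mathsf t=0$.

Proposition \ref{prop:state} and Lemma \ref{lem:constraints} now give (i). Part (ii) follows from \eqref{eq:decay} and Proposition \ref{prop:state}.

For (iii), note that $B$ and $-B$ are disjoint. Since $\Re s(p)\le\lambda$ and $|s(p)|\ge\nu$, Plancherel's theorem gives
\begin{equation}\label{eq:seed}
\|\partial_t^2h_\varphi(t)\|_{L^2}\ge c\|\varphi\|e^{\lambda t},\qquad t\le0 .
\end{equation}
In our coordinates, $R_{0i0j}=-\frac12\partial_t^2h_{ij}+O(|\partial_th|^2)$. By \eqref{eq:decay}, the contributions of $u$ and of the quadratic term have $L^2$-norm at most $C\|\varphi\|^2e^{2\nu t}$ for $t\le-1$. As $2\nu>\lambda$, this proves (iii) for small $\varphi$.

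Finally, suppose that $\varphi$ and $\varphi'$ give the same metric. Then $\|\partial_t^2h_{\varphi-\varphi'}(t)\|_{L^2}=O(e^{2\nu t})$ as $t\to-\infty$, and \eqref{eq:seed} forces $\varphi=\varphi'$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMM} P.~R. Anderson, C. Molina-Par\'is, E. Mottola, \emph{Linear response, validity of semiclassical gravity, and the stability of flat space}, Phys. Rev. D 67 (2003), 024026.
\bibitem{BGP} C. B\"ar, N. Ginoux, F. Pf\"affle, \emph{Wave Equations on Lorentzian Manifolds and Quantization}, EMS, 2007.
\bibitem{GMMPS} S. Galanda, P. Meda, S. Murro, N. Pinamonti, G. Schmid, \emph{The semiclassical Einstein--Klein--Gordon system: asymptotic analysis of Minkowski spacetime}, arXiv:2604.01047.
\bibitem{GW1} C. G\'erard, M. Wrochna, \emph{Construction of Hadamard states by pseudo-differential calculus}, Commun. Math. Phys. 325 (2014), 713.
\bibitem{GW2} C. G\'erard, M. Wrochna, \emph{Hadamard property of the in and out states for Klein--Gordon fields on asymptotically static spacetimes}, arXiv:1609.00190.
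\bibitem{GKNN} J.~K. Ghosh, E. Kiritsis, F. Nitti, V. Nourry, \emph{Quantum (in)stability of maximally symmetric space-times}, arXiv:2303.11091.
\bibitem{GS} H. Gottschalk, D. Siemssen, \emph{The cosmological semiclassical Einstein equation as an infinite-dimensional dynamical system}, arXiv:1809.03812.
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067.
\bibitem{HH} J.~B. Hartle, G.~T. Horowitz, \emph{Ground-state expectation value of the metric in the $1/N$ or semiclassical approximation to quantum gravity}, Phys. Rev. D 24 (1981), 257.
\bibitem{HW} S. Hollands, R.~M. Wald, \emph{Conservation of the stress tensor in perturbative interacting quantum field theory in curved spacetimes}, Rev. Math. Phys. 17 (2005), 227.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
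\bibitem{Ho} G.~T. Horowitz, \emph{Semiclassical relativity: the weak-field limit}, Phys. Rev. D 21 (1980), 1445.
\bibitem{Jo} R.~D. Jordan, \emph{Stability of flat spacetime in quantum gravity}, Phys. Rev. D 36 (1987), 3593.
\bibitem{JA} B.~A. Ju\'arez-Aubry, \emph{Recent developments in semiclassical gravity}, arXiv:2509.02051.
\bibitem{Ju} W. Junker, \emph{Hadamard states, adiabatic vacua and the construction of physical states for scalar quantum fields on curved spacetime}, Rev. Math. Phys. 8 (1996), 1091.
\bibitem{KV} M. Kontsevich, S. Vishik, \emph{Determinants of elliptic pseudo-differential operators}, arXiv:hep-th/9404046.
\bibitem{MV} R. Mart\'in, E. Verdaguer, \emph{Stochastic semiclassical fluctuations in Minkowski spacetime}, Phys. Rev. D 61 (2000), 124024.
\bibitem{MP} P. Meda, N. Pinamonti, \emph{Linear stability of semiclassical theories of gravity}, arXiv:2201.10288.
\bibitem{MPS} P. Meda, N. Pinamonti, D. Siemssen, \emph{Existence and uniqueness of solutions of the semiclassical Einstein equation in cosmological models}, arXiv:2007.14665.
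\bibitem{Mo} V. Moretti, \emph{Comments on the stress-energy tensor operator in curved spacetime}, Commun. Math. Phys. 232 (2003), 189.
\bibitem{PS} N. Pinamonti, D. Siemssen, \emph{Global existence of solutions of the semiclassical Einstein equation for cosmological spacetimes}, arXiv:1309.6303.
\bibitem{SVW} A. Strohmaier, R. Verch, M. Wollenberg, \emph{Microlocal analysis of quantum fields on curved spacetimes: analytic wavefront sets and Reeh--Schlieder theorems}, J. Math. Phys. 43 (2002), 5514.
\bibitem{Su} W.-M. Suen, \emph{Minkowski spacetime is unstable in semiclassical gravity}, Phys. Rev. Lett. 62 (1989), 2217.
\bibitem{To} E. Tomboulis, \emph{$1/N$ expansion and renormalization in quantum gravity}, Phys. Lett. B 70 (1977), 361.
\end{thebibliography}

\end{document}
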